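\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}

\title{Strong eigenstate thermalization and translation invariant local circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

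\begin{document}
\maketitle

\begin{abstract}
We construct a translation invariant, nearest neighbour Floquet circuit on a spin chain for which the trace is the only state invariant under space and time translations.
This proves the strong eigenstate thermalization hypothesis for the circuit: all its eigenvectors are thermal, with no exceptions.
It also proves that every initial state heats up to infinite temperature, in a time which does not grow with the size of the system.
The proof uses shift averages, like those studied by Drago and van de Ven \cite{DV}, along a light ray of the circuit.
Passing to the next light ray acts on these averages as a Kramers--Wannier duality, and an entropy balance excludes every stationary state except the trace.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper proves the strong form of the eigenstate thermalization hypothesis (ETH) for a periodically driven spin chain which is translation invariant and has nearest neighbour interactions.
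The proof goes through a uniqueness result for the invariant states of the infinite chain, \textit{cf.} Theorem \ref{Thm: main}.

The ETH goes back to Deutsch \cite{Deutsch} and Srednicki \cite{Srednicki}.
It explains thermalization in an isolated quantum system by asserting that each eigenvector of the dynamics already looks thermal.
Under a periodic drive the energy is not conserved, and the expected thermal state is the normalized trace $\tau$, \textit{i.e.} the state at infinite temperature \cite{DR,KIH,LDM}.

The standard model of a local drive is a \textbf{brickwork circuit}.
It is specified by a finite dimensional Hilbert space $\cK$ and a unitary $\mathsf U$ on $\cK\otimes\cK$.
On a ring of $2L$ sites, grouped into $L$ cells of two sites, one period of the drive is
\begin{align*}
	\mathsf F_L:=\prod_{n\in\bbZ_L}\mathsf U_{2n+1,2n+2}\prod_{n\in\bbZ_L}\mathsf U_{2n,2n+1}\,.
\end{align*}
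Let $\gamma_L$ be the cyclic shift by one cell.
The macroscopic observable associated with a local observable $a$ is $\overline\gamma_L(a):=L^{-1}\sum_{n\in\bbZ_L}\gamma_L^n(a)$.
We write $|b|^2:=b^*b$.
A chaotic circuit is expected to have the following two properties, for every local $a$.
\begin{enumerate}
	\item
	\textbf{Strong ETH.}
	With the supremum taken over all normalized eigenvectors of $\mathsf F_L$,
	\begin{align}\label{Eq: ETH}
		\lim_{L\to\infty}\sup_\Psi\big\|\big(\overline\gamma_L(a)-\tau(a)\big)\Psi\big\|=0\,.
	\end{align}
	Moreover, for any choice of orthonormal bases $(\Psi_k)_k$ of joint eigenvectors of $\mathsf F_L$ and of the shift,
	\begin{align}\label{Eq: ETH local}
		\lim_{L\to\infty}\max_{k,l}\big|\langle\Psi_k,a\Psi_l\rangle-\tau(a)\delta_{kl}\big|=0\,.
	\end{align}
	\item
	\textbf{Heating of all states.}
	With the supremum taken over all density matrices on the ring,
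	\begin{align}\label{Eq: heating}
		\lim_{L,T\to\infty}\sup_\rho\frac1T\sum_{t=0}^{T-1}
		\Tr\Big(\mathsf F_L^t\rho\,\mathsf F_L^{-t}\,\big|\overline\gamma_L(a)-\tau(a)\big|^2\Big)=0\,.
	\end{align}
	The limit is joint: no relation between $L$ and $T$ is imposed.
\end{enumerate}

There is substantial numerical support for these properties \cite{DR,KIH,LDM}, while the rigorous results are more limited.
A \emph{weak} ETH, which allows a vanishing fraction of exceptional eigenvectors, follows from translation invariance and clustering \cite{BKL,Mori}.
It also holds for integrable systems and does not imply thermalization.
Exceptional eigenvectors can occur in non-integrable models as well \cite{SM}.
The strong ETH is known for Wigner matrices \cite{CES} and for random translation invariant Hamiltonians whose interactions involve all spins at once \cite{SHRE}.
For certain free fermion chains it is known for the coarse-grained particle density \cite{ST}.
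For Clifford automata \cite{GUWZ} and dual-unitary circuits \cite{PBCP}, relaxation to the trace has been proved for special classes of initial states.
The closest result we know is due to Ippoliti and Long \cite{IL}, who establish the ETH for exactly solvable Floquet circuits derived from linear feedback shift registers.
Those circuits are not translation invariant, and they are chosen separately for each size of the system.

To our knowledge, it was open whether any translation invariant circuit of finite range satisfies \eqref{Eq: ETH} or \eqref{Eq: heating} for all local observables.
We give an explicit gate $\mathsf U$ for which \eqref{Eq: ETH}, \eqref{Eq: ETH local} and \eqref{Eq: heating} all hold.
The gate is designed for the proof and $\dim\cK$ is very large.
We obtain no rate of convergence, and we make no claim about generic gates or time-independent Hamiltonians.

Our proof uses shift averages like those of Drago and van de Ven \cite{DV}.
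They study the averages $\overline\gamma_L(a)$, which they call $\gamma$-sequences, and show that these generate a commutative algebra as $L\to\infty$ \cite[Prop.~6]{DV}.
A spin chain thus has a classical limit, whose observables take sharp values in each ergodic state.
We take such averages on a different chain, formed by the spins which cross a fixed light ray of the circuit at successive times.
Moving the ray by one step then yields a classical dynamics on the ergodic states of this \emph{temporal chain}.
Three facts control this dynamics.
\begin{enumerate}
	\item
	The step is a Kramers--Wannier duality between two $\bbZ_N$ symmetries $G_1,G_2$.
	If $G_2$ is completely broken before the step, then $G_1$ is unbroken after it.
	\item
	The group generated by $G_1$ and $G_2$ is so large that an ergodic state has to break one of them, unless it is tracial on a certain tensor factor.
	As a result, symmetry breaking persists at all steps once it is present.
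	\item
	Persistent symmetry breaking changes the entropy of a long interval by a definite amount at each step.
	This cannot happen in a stationary state.
\end{enumerate}

Several tools are borrowed.
The core of the gate is the $\bbZ_N$ version of the self-dual kicked Ising chain, for which the exchange of space and time was exploited in \cite{BKP}.
The first fact is a form of the competition between order and disorder parameters \cite{KC,Levin}.
The second combines the two-generator embedding technique of \cite{NN} with the use of anticommuting observables to determine invariant states \cite{NT}.
The overall scheme, in which an entropy count forces invariance under a finite group, is reminiscent of Rudolph's theorem on $\times2,\times3$ invariant measures \cite{Rudolph}.

Section \ref{Sec: circuit} defines the gate and the temporal chain, and shows that each invariant state of the circuit induces a self-dual state of the temporal chain.
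Section \ref{Sec: self-dual} is the central part of the paper: it proves that the trace is the only self-dual state.
Section \ref{Sec: ETH} returns to the original chain and proves the main theorem.
The group-theoretic lemma behind the second fact is proved in Appendix \ref{App: whitening}.

We close the introduction with a summary of what is proved.

\begin{theorem}[main results]
	Let $\mathsf U$ be the gate of Definition \ref{Def: gate}.
	On the infinite chain, the trace is the only state invariant under both the Floquet dynamics and the shift by one cell.

	On finite rings, every local observable satisfies the strong ETH \eqref{Eq: ETH}-\eqref{Eq: ETH local} and the heating property \eqref{Eq: heating} ---\textit{cf.} Theorem \ref{Thm: main}.
\end{theorem}

\section{The circuit and its temporal chain}
\label{Sec: circuit}

\subsection{Definition of the circuit}

Throughout, $\tau$ denotes the normalized trace of the algebra at hand and $\Ad u:=u\,\cdot\,u^*$.
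We set
\begin{align*}
	N:=2^{300}\,,\qquad K:=2^{96}\,,\qquad\zeta:=e^{2\pi i/N}\,.
\end{align*}
We will only use that $N$ is a power of $2$ and that $N>256K^3$.

Each site carries the Hilbert space $\cK:=\bbC^N\otimes\cV$.
The first factor is the \textbf{clock}.
It has a basis $|z\rangle$, $z\in\bbZ_N$, and we put
\begin{align*}
	Z|z\rangle=\zeta^z|z\rangle\,,\qquad
	X|z\rangle=|z+1\rangle\,,\qquad
	|\widehat a\rangle:=N^{-1/2}\sum_z\zeta^{az}|z\rangle\,.
\end{align*}
The second factor $\cV\simeq\bbC^K$ consists of $96$ \textbf{auxiliary qubits}, labelled by $p=(i,l)\in\bbZ_{32}\times\{1,2,3\}$.
We call $i$ the \emph{copy} and $l$ the \emph{layer} of the qubit.

Let $w_1$ be the unitary on $\cV$ which moves each copy $i$ to the copy $i+1$.
Let $w_2$ be the unitary which acts on five of the copies as follows, and trivially on all others:
\begin{center}
	\begin{tabular}{c|ccccc}
		copy&$1$&$2$&$4$&$8$&$16$\\\hline
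		gate&$\mathrm H_1$&$\mathrm{CNOT}_{12}$&$\mathrm{SWAP}_{12}$&$\mathrm{SWAP}_{23}$&$\mathrm{SWAP}_{12}$
	\end{tabular}
\end{center}
Here the subscripts are layers and $\mathrm H$ is the Hadamard gate.
Since $w_1^{32}=w_2^2=1$, we can write $w_1=e^{2\pi i\nu_1/32}$ and $w_2=e^{\pi i\nu_2}$, where $\nu_1,\nu_2$ are self-adjoint with spectra in $\{0,\ldots,31\}$ and $\{0,1\}$ respectively.
The unitaries $g_i:=e^{2\pi\sqrt{-1}\,\nu_i/N}$ satisfy
\begin{align*}
	g_1^N=g_2^N=1\,,\qquad g_1^{N/32}=w_1\,,\qquad g_2^{N/2}=w_2\,.
\end{align*}
Modulo scalars, $w_1^{16}$ and $w_2$ are distinct and non-trivial.
Hence, modulo scalars, $g_1$ and $g_2$ generate two cyclic groups of order $N$ with different involutions.
These groups intersect trivially, that is,
\begin{align}\label{Eq: independence of g}
	g_1^a\in\bbC\,g_2^b\quad\Longrightarrow\quad a=b=0\text{ in }\bbZ_N\,.
\end{align}

We denote by $B$ the left site of a cell and by $A$ its right site.
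We also single out the two labels $p_0:=(16,1)$ and $p_2:=(3,1)$.

\begin{definition}\label{Def: gate}
	Consider the following unitaries on a cell.
	\begin{enumerate}[(i)]
		\item
		$U_0$ acts on the two clocks by $U_0|\widehat a\rangle_A|b\rangle_B:=\zeta^{ab}|b\rangle_A|a\rangle_B$.
		\item
		$V_i:=\sum_z|z\rangle\langle z|\otimes g_i^z$, $i=1,2$, acts on the site $B$.
		\item
		$\Sigma$ permutes the auxiliary qubits.
		It exchanges $A_p$ and $B_p$ for $p\neq p_0,p_2$, it fixes $B_{p_0}$, and it moves the contents of the remaining three qubits along the cycle $B_{p_2}\to A_{p_0}\to A_{p_2}\to B_{p_2}$.
	\end{enumerate}
	We set $U:=V_1U_0V_2^*\Sigma$.
	The \textbf{gate} $\mathsf U$ is $U$ followed by the exchange of the two sites.
\end{definition}

A computation on the vectors $|\widehat a\rangle_A|b\rangle_B$ shows that $U_0^*\,\cdot\,U_0$ maps $Z_A$, $Z_B$, $X_B$, $X_A$ to $Z_B$, $X_A^{-1}$, $Z_AZ_B^{-1}$, $X_AX_B$ respectively.
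Moreover $V_iXV_i^*=X\otimes g_i$.
Therefore, for all $f\in B(\cV)$,
\begin{align}
	\label{Eq: gate Z}
	U^*Z_AU&=Z_B\,,
	&U^*Z_BU&=X_A^{-1}\,,
	\\\label{Eq: gate X}
	U^*X_AU&=X_A\,\Sigma^*(X\otimes g_2)_B\Sigma\,,
	&U^*(X\otimes g_1)_BU&=Z_AZ_B^{-1}\,,
	\\\label{Eq: gate f}
	U^*f_AU&=\Sigma^*f_A\Sigma\,,
	&U^*(V_1fV_1^*)_BU&=\Sigma^*(V_2fV_2^*)_B\Sigma\,.
\end{align}

\subsection{The temporal chain}

Let $\cA:=\bigotimes_{x\in\bbZ}B(\cK)$ be the quasi-local algebra of the infinite chain.
The cell $n$ consists of the sites $2n$ and $2n+1$.
For $c\in B(\cK)$ we write $c_{B,n}$ and $c_{A,n}$ for its copies on these two sites.
We denote by $\gamma$ the shift by one cell and by $\cF$ the Floquet automorphism, so that $\cF(a)=\mathsf F_L^*a\mathsf F_L$ for local $a$ and large $L$.

It is convenient to work in a moving frame.
Let $\alpha$ be the automorphism of $\cA$ given by
\begin{align*}
	\alpha(c_{A,n}):=U_n^*c_{A,n}U_n\,,\qquad
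	\alpha(c_{B,n+1}):=U_n^*c_{B,n}U_n\,,
\end{align*}
where $U_n$ is the copy of $U$ in the cell $n$.
It commutes with $\gamma$.
Let $\mathcal E$ be the Heisenberg evolution under the layer $\prod_n\mathsf U_{2n,2n+1}$, and let $\varsigma$ be the shift by one site.
Then $\alpha=\mathcal E\varsigma^{-1}$ and $\cF=\mathcal E\varsigma^{-1}\mathcal E\varsigma$, whence
\begin{align}\label{Eq: F and alpha}
	\cF=\alpha^2\gamma\,.
\end{align}

For an operator $y$ on a cell, let $y_{s,n}$ be the image under $\alpha^{s+n}$ of its copy in the cell $n$.
Thus $\alpha$ raises $s$ by one, while $\alpha\gamma$ raises $n$ by one.
We abbreviate $c^A_{s,n}:=(c_A)_{s,n}$ and $c^B_{s,n}:=(c_B)_{s,n}$, and we denote by $\cA_{s,n}$ and $\cB_{s,n}$ the corresponding copies of $B(\cK)$.
The definition of $\alpha$ becomes
\begin{align}\label{Eq: square}
	c^A_{s+1,n}=(U^*c_AU)_{s,n}\,,\qquad
	c^B_{s,n+1}=(U^*c_BU)_{s,n}\,.
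\end{align}

\begin{remark}\label{Rmk: paths}
	Attach $\cA_{s,n}$ to the edge of $\bbZ^2$ from $(s,n)$ to $(s,n+1)$, and $\cB_{s,n}$ to the edge from $(s+1,n)$ to $(s,n)$.
	By a \emph{path} we mean a lattice path made of such north and west steps.
	The sites of the chain form the zigzag path of the edges with $s+n=0$.
	By Equation \eqref{Eq: square}, the two paths around a unit square give two tensor factorizations of the same algebra.

	Every finite path can be prolonged to a path obtained from the zigzag by finitely many flips across unit squares.
	Hence the algebras on the edges of a path commute and generate their tensor product.
	The generated algebra depends only on the endpoints of the path.
\end{remark}

Let $\cC:=\bigotimes_{s\in\bbZ}B(\cK)$ be a second spin chain, with shift $\theta$.
We call it the \textbf{temporal chain}.
By Remark \ref{Rmk: paths} there are $*$-homomorphisms
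\begin{align}\label{Eq: jn}
	j_n\colon\cC\to\cA\,,\qquad j_n(c_s):=c^B_{s,n}\,,\qquad\text{with}\qquad
	j_n\theta=\alpha j_n\,,\quad j_{n+1}=\alpha\gamma j_n\,.
\end{align}

\subsection{Kramers--Wannier duality}

We now compare $j_n$ with $j_{n+1}$.
Let $G:=\bigotimes_s\Ad X_s$ be the global $\bbZ_N$ symmetry of $\cC$.
Its fixed point algebra $\cC^G$ is generated by the auxiliary qubits together with the unitaries
\begin{align*}
	e_{2s}:=X_s\,,\qquad e_{2s+1}:=Z_sZ_{s+1}^{-1}\,.
\end{align*}
They satisfy $e_k^N=1$ and $e_{k+1}e_k=\zeta e_ke_{k+1}$, all other pairs commute, and their ordered monomials are orthonormal with respect to $\tau$.
Hence there is a trace preserving automorphism $\kappa$ of $\cC^G$ which fixes the auxiliary qubits and maps $e_k$ to $e_{k-1}$:
\begin{align*}
	\kappa(X_s)=Z_{s-1}Z_s^{-1}\,,\qquad\kappa(Z_sZ_{s+1}^{-1})=X_s\,.
\end{align*}
This is the Kramers--Wannier duality.

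Set $d_{p_0}:=0$, $d_{p_2}:=2$ and $d_p:=1$ for all other labels.
Let $\lambda$ be the automorphism of $\cC$ which fixes the clocks and maps the qubit $p$ at the site $s$ to the qubit $p$ at the site $s-d_p$.
We define
\begin{align*}
	\beta_1:=\bigotimes_s\Ad V_1\,,\qquad\beta_2:=\lambda\circ\bigotimes_s\Ad V_2\,.
\end{align*}
The maps $\kappa,\beta_1,\beta_2$ commute with $\theta$.

\begin{definition}
	A $\theta$-invariant state $\varphi$ on $\cC$ is \textbf{self-dual} if $\varphi\circ\beta_1=\varphi\circ\beta_2\circ\kappa$ on $\cC^G$.
\end{definition}

\begin{proposition}\label{Prop: invariant states are self-dual}
	Let $\omega$ be a state on $\cA$ invariant under $\alpha$ and $\gamma$.
	Then $\omega\circ j_n$ does not depend on $n$ and is self-dual.
\end{proposition}
\begin{proof}
	In view of Equation \eqref{Eq: jn}, it suffices to prove that $j_{n+1}\beta_1=j_n\beta_2\kappa$ on the generators of $\cC^G$.

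	By the first identities in \eqref{Eq: gate f} and \eqref{Eq: square}, the qubit $p\neq p_0,p_2$ of $\cA_{s,n}$ is the qubit $p$ of $\cB_{s-1,n}$.
	Similarly, the qubits $p_0$ and $p_2$ of $\cA_{s,n}$ are the qubits $p_2$ of $\cB_{s-1,n}$ and of $\cB_{s-2,n}$ respectively.
	It follows that $(\Sigma^*c_B\Sigma)_{s,n}=j_n\lambda(c_s)$ for all $c\in B(\cK)$.
	Equations \eqref{Eq: gate Z}-\eqref{Eq: gate f} now give
	\begin{align*}
		j_{n+1}\beta_1(X_s)&=Z^A_{s,n}(Z^B_{s,n})^{-1}=Z^B_{s-1,n}(Z^B_{s,n})^{-1}=j_n\beta_2(Z_{s-1}Z_s^{-1})\,,
		\\
		j_{n+1}\beta_1(Z_sZ_{s+1}^{-1})&=(X^A_{s,n})^{-1}X^A_{s+1,n}=\big(\Sigma^*(X\otimes g_2)_B\Sigma\big)_{s,n}=j_n\beta_2(X_s)\,,
		\\
		j_{n+1}\beta_1(f_s)&=\big(\Sigma^*(V_2fV_2^*)_B\Sigma\big)_{s,n}=j_n\beta_2(f_s)\,,
	\end{align*}
	for all $f\in B(\cV)$.
\end{proof}

\section{Self-dual states of the temporal chain}
\label{Sec: self-dual}

This section proves that $\tau$ is the only self-dual state.
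Section \ref{Subsec: order} describes how symmetry breaking behaves under the duality, and Section \ref{Subsec: entropy} computes its effect on the entropy.
The two results are combined in Section \ref{Subsec: uniqueness}.

\subsection{Shift averages and symmetry breaking}
\label{Subsec: order}

For $a\in\cC$ we consider the averages $\overline a_m:=m^{-1}\sum_{s=1}^m\theta^s(a)$.
They are the counterpart, on the infinite temporal chain, of the $\gamma$-sequences of \cite{DV}.
The shift is asymptotically abelian on $\cC$ and on $\cC^G$.
For both algebras we will use two standard consequences \cite[\S4.3]{BR}.
\begin{enumerate}[(a)]
	\item
	Every $\theta$-invariant state is the barycentre of a unique probability measure on the ergodic (\textit{i.e.} extremal $\theta$-invariant) states.
	\item
	A $\theta$-invariant state $\psi$ is ergodic if and only if all averages become sharp:
	\begin{align}\label{Eq: sharp averages}
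		\lim_{m\to\infty}\psi\big(|\overline a_m-\psi(a)|^2\big)=0\qquad\text{for all local }a\,.
	\end{align}
	In particular, ergodic states on $\cC$ restrict to ergodic states on $\cC^G$.
\end{enumerate}

The two symmetries mentioned in the introduction are $G_i:=\beta_iG\beta_i^{-1}$, that is,
\begin{align*}
	G_1=\bigotimes_s\Ad(X\otimes g_1)\,,\qquad
	G_2=\lambda\circ\bigotimes_s\Ad(X\otimes g_2)\circ\lambda^{-1}\,.
\end{align*}

\begin{definition}
	Let $\varphi,\varphi'$ be states on $\cC$.
	\begin{enumerate}[(i)]
		\item
		We denote by $o_i(\varphi)$ the size of the orbit of $\varphi$ under $G_i$.
		It equals the size of the orbit of $\varphi\circ\beta_i$ under $G$, and it divides $N$.
		\item
		We call $\varphi$ \textbf{white} if $\varphi=\chi\otimes\tau$, where $\chi$ is a state of the clocks and $\tau$ is the trace of the auxiliary qubits.
		\item
		We call $(\varphi,\varphi')$ a \textbf{dual pair} if both states are ergodic and $\varphi'\circ\beta_1=\varphi\circ\beta_2\circ\kappa$ on $\cC^G$.
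	\end{enumerate}
\end{definition}

The unitaries $w_1,w_2$ were chosen to make the following lemma true.
Its proof is given in Appendix \ref{App: whitening}.

\begin{lemma}\label{Lem: whitening}
	If $o_1(\varphi)\leq N/32$ and $o_2(\varphi)\leq N/2$, then $\varphi$ is white.
\end{lemma}

Expectations in a white state $\varphi=\chi\otimes\tau$ are easy to compute.
Let $M$ be a scalar multiple of a finite product $\prod_sZ_s^{b_s}X_s^{c_s}$, and let $f=\bigotimes_sf_s$ be a finite product of auxiliary operators.
We have $\varphi\circ\lambda=\varphi$, and $V_i(Z^bX^c\otimes h)V_i^*=\sum_zZ^b|z+c\rangle\langle z|\otimes g_i^{z+c}hg_i^{-z}$ for $h\in B(\cV)$.
Therefore
\begin{align}\label{Eq: white expectation}
	\varphi\circ\beta_i(M\otimes f)=\chi(M)\prod_s\tau(g_i^{c_s}f_s)\,.
\end{align}

\begin{proposition}\label{Prop: dual pairs}
	Let $(\varphi,\varphi')$ be a dual pair. Then:
	\begin{enumerate}[(i)]
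		\item\label{Item: exclusion}
		$o_2(\varphi)\,o_1(\varphi')\leq N$.
		\item\label{Item: white}
		If $\varphi$ is white, then $o_1(\varphi')=1$.
		If $\varphi'$ is white, then $o_2(\varphi)=1$.
		\item\label{Item: both white}
		If both states are white, then $\varphi=\tau$.
	\end{enumerate}
\end{proposition}
\begin{proof}
	The states $\psi:=\varphi\circ\beta_2$ and $\psi':=\varphi'\circ\beta_1$ are ergodic, and $\psi'=\psi\circ\kappa$ on $\cC^G$.
	We say that a local operator $a$ has \emph{charge} $j\in\bbZ_N$ if $G(a)=\zeta^{-j}a$.
	In this case $a=a_0Z_0^j$ for a local $a_0\in\cC^G$.

	Assume that $a$ has charge $j$ and that $\eta:=|\psi'(a)|^2>0$.
	Consider
	\begin{align*}
		Y_m:=\kappa\big(\theta^{-3m}(\overline a_m)\,\theta^{2m}(\overline a_m)^*\big)\,.
	\end{align*}
	Equation \eqref{Eq: sharp averages} for $\psi'$, applied to $a$ and to $a^*$, gives
	\begin{align}\label{Eq: string order}
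		\psi\big(|Y_m-\eta|^2\big)\to0\,,\qquad\psi\big(|Y_m^*-\eta|^2\big)\to0\,.
	\end{align}
	On the other hand, $Y_m$ is the average over $-3m<s\leq-2m$ and $2m<t\leq3m$ of the strings
	\begin{align}\label{Eq: strings}
		\theta^s\big(\kappa(a_0)\big)\,(X_sX_{s+1}\cdots X_{t-1})^j\,\theta^t\big(\kappa(a_0)\big)^*\,.
	\end{align}

	\begin{description}
		\item[$\boxed{\rm(i)}$]
		For local $b$ and large $m$, Equation \eqref{Eq: strings} implies $Y_mb=G^j(b)Y_m$.
		We evaluate this identity in $\psi$ and use \eqref{Eq: string order}, obtaining $\eta\,\psi(b)=\eta\,\psi(G^j(b))$.
		Thus $\psi$ is $G^j$-invariant.

		Let $J\subseteq\bbZ_N$ be the subgroup generated by the charges of the local operators with non-zero expectation in $\psi'$.
		The stabilizer of $\psi'$ is the annihilator of $J$, so that $|J|=o_1(\varphi')$.
		We have just shown that the stabilizer of $\psi$ contains $J$.
		Hence $o_2(\varphi)\leq N/o_1(\varphi')$.

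		\item[$\boxed{\rm(ii)}$]
		Assume that $\varphi$ is white and $o_1(\varphi')>1$.
		Then we can choose $a$ as above with $j\neq0$.
		By \eqref{Eq: independence of g} the unitary $g_2^j$ is not a scalar, so $|\tau(g_2^j)|<1$.
		Expand $\kappa(a_0)$ into finitely many terms of the form $M\otimes f$ and apply Equation \eqref{Eq: white expectation} to the strings \eqref{Eq: strings}.
		For large $m$ we find $|\psi(Y_m)|\leq C|\tau(g_2^j)|^m$, where $C$ depends only on $a$.
		This contradicts $\psi(Y_m)\to\eta>0$.
		The second assertion follows in the same way, with $\kappa^{-1}$ and $g_1$ in place of $\kappa$ and $g_2$.

		\item[$\boxed{\rm(iii)}$]
		Let $\varphi=\chi\otimes\tau$ and $\varphi'=\chi'\otimes\tau$.
		By (ii) the state $\varphi$ is $G_2$-invariant, hence $\chi$ is $G$-invariant.
		It therefore suffices to evaluate $\chi$ on the $G$-invariant monomials.
		Up to a phase, these are
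		\begin{align*}
			M=\prod_s(Z_{s-1}Z_s^{-1})^{c_s'}\prod_sX_s^{c_s}=\kappa(M')\,,\qquad
			M':=\prod_sX_s^{c_s'}\prod_s(Z_sZ_{s+1}^{-1})^{c_s}\,.
		\end{align*}
		We have $\psi(M\otimes f)=\psi'(M'\otimes f)$ for all $f$.
		By Equation \eqref{Eq: white expectation} this means that
		\begin{align*}
			\chi(M)\bigotimes_sg_2^{c_s}=\chi'(M')\bigotimes_sg_1^{c_s'}\,.
		\end{align*}
		If $\chi(M)\neq0$, then $g_2^{c_s}$ and $g_1^{c_s'}$ are proportional for every $s$.
		By \eqref{Eq: independence of g} all exponents vanish, so that $M=1$.
		Hence $\chi=\tau$.\qedhere
	\end{description}
\end{proof}

\subsection{The entropy balance}
\label{Subsec: entropy}

For a state $\psi$ and a finite dimensional unital $*$-subalgebra $\cN$, let $D(\psi,\cN)$ be the relative entropy of $\psi|_\cN$ with respect to $\tau|_\cN$.
The conditional entropy of a $k$-level system lies in $[-\log k,\log k]$ \cite{OP}.
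Hence, if $M_k(\bbC)$ is a matrix algebra commuting with $\cN$,
\begin{align}\label{Eq: adding a factor}
	0\leq D\big(\psi,\cN\otimes M_k(\bbC)\big)-D(\psi,\cN)\leq2\log k\,.
\end{align}
The difference vanishes if and only if $\psi=\psi|_\cN\otimes\tau$ on $\cN\otimes M_k(\bbC)$.
In particular, replacing one tensor factor $M_k(\bbC)$ by another changes $D$ by at most $2\log k$.

\begin{proposition}\label{Prop: entropy balance}
	Let $\pi$ be a probability measure on the dual pairs $(\varphi,\varphi')$ whose two marginals coincide.
	Then
	\begin{align*}
		\bigg|\int\big(\log o_2(\varphi)-\log o_1(\varphi')\big)\,\mathrm d\pi\bigg|\leq3\log K\,.
	\end{align*}
\end{proposition}
\begin{proof}
	For $m\geq2$ let $\cP_m\subset\cC$ be the algebra of the sites $1,\ldots,m$.
	Let $\cQ_m$ be the algebra generated by $Z_0,\ldots,Z_m$, by $X_1,\ldots,X_{m-1}$ and by the auxiliary qubits at the sites $1,\ldots,m$.
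	Both algebras are globally invariant under $G$ and under $\bigotimes_s\Ad V_i$.
	We set
	\begin{align*}
		\Delta_m(\psi):=D(\psi,\cP_m)+D(\psi,\cQ_m)\,,\qquad E:=\frac1N\sum_{k\in\bbZ_N}G^k\,.
	\end{align*}
	Fix a dual pair and let $\psi:=\varphi\circ\beta_2$ and $\psi':=\varphi'\circ\beta_1$.
	We follow $\Delta_m$ along the sequence $\varphi,\ \psi,\ \psi\circ E,\ \psi'\circ E,\ \psi',\ \varphi'$.

	\begin{description}
		\item[$\boxed{\beta_i}$]
		Clearly $\Delta_m(\psi')=\Delta_m(\varphi')$.
		The algebra $\beta_2(\cP_m)=\lambda(\cP_m)$ is obtained from $\cP_m$ by replacing $\sum_pd_p=96$ qubits with $96$ others.
		The same holds for $\cQ_m$.
		Equation \eqref{Eq: adding a factor} gives
		\begin{align*}
			|\Delta_m(\psi)-\Delta_m(\varphi)|\leq4\log K\,.
		\end{align*}

		\item[$\boxed{\kappa}$]
		Let $\cN\in\{\cP_m,\cQ_m\}$.
		Since $E$ is the trace preserving conditional expectation of $\cN$ onto $\cN^G$, we have $D(\psi\circ E,\cN)=D(\psi,\cN^G)$.
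		Similarly $D(\psi'\circ E,\cN)=D(\psi',\cN^G)=D(\psi,\kappa(\cN^G))$.

		Besides the auxiliary qubits, $\cP_m^G$ is generated by $e_2,\ldots,e_{2m}$, while $\cQ_m^G$ is generated by $e_1,\ldots,e_{2m-1}$.
		Thus $\kappa(\cP_m^G)=\cQ_m^G$.
		Moreover, $\kappa(\cQ_m^G)$ is obtained from $\theta^{-1}(\cP_m^G)$ by replacing the auxiliary qubits at the site $0$ with those at the site $m$.
		Therefore
		\begin{align*}
			|\Delta_m(\psi'\circ E)-\Delta_m(\psi\circ E)|\leq2\log K\,.
		\end{align*}

		\item[$\boxed{E}$]
		Let $\psi_1,\ldots,\psi_o$ be the distinct states in the $G$-orbit of $\psi$, where $o=o_2(\varphi)$.
		Their mean is $\psi\circ E$, and they all have the same value of $D(\,\cdot\,,\cN)$.
		Hence $D(\psi,\cN)-D(\psi\circ E,\cN)$ is the Holevo quantity of the uniform ensemble $(\psi_k|_\cN)_k$.
		It lies in $[0,\log o]$.

		Choose a local self-adjoint $a$ for which the numbers $\psi_k(a)$ are distinct.
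		After dropping a bounded number of terms, $\overline a_m$ belongs to $\cN$.
		The states $\psi_k$ are ergodic.
		By \eqref{Eq: sharp averages}, measuring this observable identifies $k$ with an error probability which tends to $0$.
		The Holevo quantity dominates the mutual information between $k$ and the outcome of any measurement \cite{OP}, so it tends to $\log o$.
		The same argument applies to $\psi'$.
		We conclude that
		\begin{align*}
			\varepsilon_m&:=\Delta_m(\psi)-\Delta_m(\psi\circ E)\longrightarrow2\log o_2(\varphi)\,,
			\\
			\varepsilon_m'&:=\Delta_m(\psi')-\Delta_m(\psi'\circ E)\longrightarrow2\log o_1(\varphi')\,,
		\end{align*}
		and that $\varepsilon_m,\varepsilon_m'\in[0,2\log N]$.
	\end{description}

	The three steps add up to
	\begin{align*}
		\big|\Delta_m(\varphi)-\Delta_m(\varphi')-\varepsilon_m+\varepsilon_m'\big|\leq6\log K\,.
	\end{align*}
	We integrate with respect to $\pi$.
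	For fixed $m$ the function $\Delta_m$ is bounded and continuous.
	Since the marginals coincide, the first two terms cancel.
	Letting $m\to\infty$, the claim follows by dominated convergence.
\end{proof}

\subsection{Uniqueness of the self-dual state}
\label{Subsec: uniqueness}

\begin{proposition}\label{Prop: unique self-dual state}
	The trace is the only self-dual state on $\cC$.
\end{proposition}
\begin{proof}
	Let $\mu$ be the ergodic decomposition of a self-dual state.
	Consider the images of $\mu$ under the maps $\varphi\mapsto\varphi\circ\beta_1|_{\cC^G}$ and $\varphi\mapsto\varphi\circ\beta_2\circ\kappa$.
	Both are carried by the ergodic states of $\cC^G$, and by self-duality they have the same barycentre.
	By uniqueness of the ergodic decomposition they coincide.
	Disintegrate $\mu$ along each of the two maps and take the conditionally independent product over the common image.
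	We obtain a probability measure $\pi$ on the dual pairs, both of whose marginals are $\mu$.

	Consider the Borel sets
	\begin{align*}
		\mathsf S_1:=\{o_1\geq N/16\}\,,\qquad\mathsf S_2:=\{o_2=N\}\,.
	\end{align*}
	Orbit sizes are powers of $2$.
	Hence, by Lemma \ref{Lem: whitening}, every state outside $\mathsf S_1\cup\mathsf S_2$ is white.
	We now show that both sets are $\mu$-null.

	\begin{description}
		\item[$\boxed{\mathsf S_2}$]
		Let $(\varphi,\varphi')$ be a dual pair with $\varphi\in\mathsf S_2$.
		By Proposition \ref{Prop: dual pairs}, $o_1(\varphi')=1$ and $\varphi'$ is not white.
		Therefore $\varphi'\in\mathsf S_2$.
		The events $\{\varphi\in\mathsf S_2\}\subseteq\{\varphi'\in\mathsf S_2\}$ have the same $\pi$-probability, so they agree almost surely.

		If $\mu(\mathsf S_2)>0$, the measure obtained by conditioning $\pi$ on this event still has equal marginals.
		For this measure $\log o_2(\varphi)-\log o_1(\varphi')=\log N>3\log K$ almost surely.
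		This contradicts Proposition \ref{Prop: entropy balance}.

		\item[$\boxed{\mathsf S_1}$]
		Let $(\varphi,\varphi')$ be a dual pair with $\varphi'\in\mathsf S_1$.
		By Proposition \ref{Prop: dual pairs}, $o_2(\varphi)\leq16$ and $\varphi$ is not white.
		Therefore $\varphi\in\mathsf S_1$.
		If $\mu(\mathsf S_1)>0$, we condition as before.
		Now $\log o_1(\varphi')-\log o_2(\varphi)\geq\log(N/256)>3\log K$ almost surely, which is again a contradiction.
	\end{description}

	Thus $\pi$-almost every dual pair consists of two white states.
	By Proposition \ref{Prop: dual pairs}-(\ref{Item: both white}), $\mu$ is concentrated on $\tau$.
\end{proof}

\section{Eigenstate thermalization}
\label{Sec: ETH}

Propositions \ref{Prop: invariant states are self-dual} and \ref{Prop: unique self-dual state} determine an invariant state on each temporal chain $j_n(\cC)$.
These algebras are built from the edges $\cB_{s,n}$ only.
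In Section \ref{Subsec: no solitons} we exclude conserved operators on the remaining edges.
In Section \ref{Subsec: main theorem} we deduce the main theorem.

\subsection{Absence of conserved operators along a light ray}
\label{Subsec: no solitons}

For $k\geq0$ let $\cR_s^{(k)}$ be the algebra generated by $\cA_{s,1},\ldots,\cA_{s,k}$, with $\cR_s^{(0)}=\bbC$.

\begin{lemma}\label{Lem: no solitons}
	If $x\in\cR_0^{(k)}$ and $\alpha(x)=x$, then $x$ is a scalar.
\end{lemma}
\begin{proof}
	We use induction on $k$, the case $k=0$ being trivial.
	Let $\cR_s'$ be the algebra generated by $\cA_{s,2},\ldots,\cA_{s,k}$.
	Since $\cR_0'=\alpha\gamma(\cR_0^{(k-1)})$, the inductive hypothesis applies to $\cR_0'$.
	All commutation relations between edges used below follow from Remark \ref{Rmk: paths}.

	\begin{description}
		\item[$\boxed{\text{Reduction}}$]
		For every $s$ we have $x=\alpha^s(x)\in\cR_s^{(k)}$, so $x$ commutes with $\cB_{s,1}$.
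		As seen in the proof of Proposition \ref{Prop: invariant states are self-dual}, $Z^A_{0,1}$ and each auxiliary qubit of $\cA_{0,1}$ lie in $\cB_{-1,1}$ or in $\cB_{-2,1}$.
		Thus $x$ commutes with all of them, which means that
		\begin{align*}
			x=\sum_{j\in\bbZ_N}(Z^A_{0,1})^jx_j\,,\qquad x_j\in\cR_0'\,.
		\end{align*}
		Let $Y:=(X\otimes g_1)^B_{0,2}$.
		This unitary commutes with $\cR_0'$, and Equations \eqref{Eq: gate Z}-\eqref{Eq: gate X} give $Z^A_{0,1}=Z^A_{1,1}Y$.
		The operators $Y^jx_j$ and $\alpha(x_j)$ belong to the algebra of the paths from $(1,2)$ to $(0,k+1)$.
		This algebra and $\cA_{1,1}$ are commuting tensor factors.
		Comparing the powers of $Z^A_{1,1}$ in the identity $\alpha(x)=x$, we find
		\begin{align*}
			\alpha(x_j)=Y^jx_j\,.
		\end{align*}
		In particular $x_0$ and all $x_j^*x_j$ are fixed by $\alpha$, so they are scalars.

		Suppose that $x_j\neq0$ for some $j\neq0$.
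		Then $x_j$ is a multiple of a unitary.
		Since some multiple of $j$ equals $N/2$ in $\bbZ_N$, a power of this unitary is a unitary $y\in\cR_0'$ with
		\begin{align}\label{Eq: twisted soliton}
			\alpha(y)=Y^{N/2}y\,,\qquad Y^{N/2}=(X^{N/2}\otimes w_1^{16})^B_{0,2}\,.
		\end{align}
		It remains to show that no such $y$ exists.

		\item[$\boxed{\eqref{Eq: twisted soliton}}$]
		If $k=1$, then $y$ is a scalar while $Y^{N/2}\neq1$, so \eqref{Eq: twisted soliton} is impossible.
		Let $k\geq2$.
		Denote by $u$ and $u'$ the Pauli matrix $\sigma^x$ on the qubits of $\cB_{0,2}$ with labels $(0,1)$ and $p_0=(16,1)$ respectively.
		By Equation \eqref{Eq: gate f}, $u\in\cA_{1,2}\subseteq\cR_1'$.
		Since $y$ commutes with $\cB_{0,2}$,
		\begin{align*}
			u'=Y^{N/2}uY^{-N/2}=\alpha(y)\,u\,\alpha(y)^*\in\cR_1'\,.
		\end{align*}
		Hence $u'$ commutes with $\cB_{0,k+1}$.

		Consider the operators $Z^B_{0,2}$ and $Z^B_{0,n+1}=(X^A_{0,n})^{-1}$, $2\leq n\leq k$.
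		They act on the clocks of distinct edges of one path.
		Let $P$ be their joint spectral projection for the eigenvalue $1$.
		Then $P\neq0$, and $P$ commutes with the auxiliary qubits of $\cB_{0,2}$.

		Let $v_n$ be $\sigma^z$ on the qubit $p_0$ of $\cB_{0,n}$.
		When the clocks are in the state $|\widehat0\rangle_A|0\rangle_B$, the gate $U$ acts on the auxiliary qubits as $\Sigma$, which fixes $B_{p_0}$.
		Thus $v_{n+1}P=v_nP$ for $2\leq n\leq k$, and so $v_{k+1}P=v_2P$.
		But $u'$ commutes with $v_{k+1}P$ and anticommutes with $v_2P\neq0$.
		This is a contradiction.\qedhere
	\end{description}
\end{proof}

\subsection{Uniqueness of the invariant state and the strong ETH}
\label{Subsec: main theorem}

\begin{proposition}\label{Prop: unique invariant state}
	The trace is the only state on $\cA$ invariant under $\alpha$ and $\gamma$.
\end{proposition}
\begin{proof}
	Let $\omega$ be such a state.
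	By Propositions \ref{Prop: invariant states are self-dual} and \ref{Prop: unique self-dual state}, $\omega\circ j_n=\tau$ for all $n$.
	Fix $k\geq1$ and write $\cR_s:=\cR_s^{(k)}$.
	Let $\cB_{[s,t),n}$ be the algebra generated by $\cB_{s,n},\ldots,\cB_{t-1,n}$.
	By Remark \ref{Rmk: paths}, the algebra of the paths from $(m,1)$ to $(0,k+1)$ is
	\begin{align*}
		\cN_m:=\cR_0\otimes\cB_{[0,m),1}=\cR_m\otimes\cB_{[0,m),k+1}\,.
	\end{align*}
	Set $\delta_m:=D(\omega,\cN_m)-D(\omega,\cR_0)$.
	Since $\omega$ is tracial on $\cB_{[0,m),1}$, Equation \eqref{Eq: adding a factor} gives $0\leq\delta_m\leq2k\log(NK)$.

	We apply strong subadditivity \cite{OP} to the factorization
	\begin{align*}
		\cN_{m+l}=\cB_{[0,m),k+1}\otimes\cR_m\otimes\cB_{[m,m+l),1}\,.
	\end{align*}
	The first two factors generate $\cN_m$, and the last two generate $\alpha^m(\cN_l)$.
	By $\alpha$-invariance we obtain $\delta_{m+l}\geq\delta_m+\delta_l$.
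	A bounded, non-negative, superadditive sequence vanishes, so $\delta_m=0$ for all $m$.

	Let $x\in\cR_0$ be the density of $\omega|_{\cR_0}$ with respect to $\tau$.
	By the equality case in \eqref{Eq: adding a factor}, $x$ is also the density of $\omega|_{\cN_m}$.
	Since $D(\omega,\cR_m)=D(\omega,\cR_0)$, the second factorization of $\cN_m$ shows in the same way that this density equals $\alpha^m(x)$.
	Thus $\alpha(x)=x$, and Lemma \ref{Lem: no solitons} yields $x=1$.

	Hence $\omega=\tau$ on $\cN_m$ for all $k$ and $m$.
	Every local observable can be moved into one of these algebras by powers of $\alpha$ and $\gamma$.
	Therefore $\omega=\tau$.
\end{proof}

All the ingredients of the main result are now in place.

\begin{theorem}\label{Thm: main}
	Let $\mathsf U$ be the gate of Definition \ref{Def: gate}.
	Then $\tau$ is the only state on $\cA$ invariant under $\cF$ and $\gamma$.
	Moreover, Equations \eqref{Eq: ETH}, \eqref{Eq: ETH local} and \eqref{Eq: heating} hold for every local observable $a$.
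\end{theorem}
\begin{proof}
	Let $\omega$ be invariant under $\cF$ and $\gamma$.
	By Equation \eqref{Eq: F and alpha} it is $\alpha^2$-invariant.
	Proposition \ref{Prop: unique invariant state} then gives $\frac12(\omega+\omega\circ\alpha)=\tau$.
	Since $\tau$ is extremal among the $\gamma$-invariant states, $\omega=\tau$.

	For the remaining claims we may assume that $\tau(a)=0$.
	\begin{description}
		\item[$\boxed{\eqref{Eq: heating}}$]
		For a density matrix $\rho$ on the ring and a local $b$, set
		\begin{align*}
			\omega_{\rho,L,T}(b):=\frac1T\sum_{t=0}^{T-1}\Tr\big(\mathsf F_L^t\rho\,\mathsf F_L^{-t}\,\overline\gamma_L(b)\big)\,.
		\end{align*}
		The unitary $\mathsf F_L$ commutes with the shift.
		Hence, for large $L$, this number does not change if $b$ is replaced by $\gamma(b)$, and it changes by at most $2\|b\|/T$ if $b$ is replaced by $\cF(b)$.
		Thus every limit point as $L,T\to\infty$, for an arbitrary choice of the density matrices, is a state on $\cA$ invariant under $\cF$ and $\gamma$.
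		By compactness, $\omega_{\rho,L,T}(b)\to\tau(b)$ uniformly in $\rho$.

		Let $a_m:=m^{-1}\sum_{n=1}^m\gamma^n(a)$.
		For large $L$ we have $\overline\gamma_L(a)=\overline\gamma_L(a_m)$, so the Kadison--Schwarz inequality gives $|\overline\gamma_L(a)|^2\leq\overline\gamma_L(|a_m|^2)$.
		The upper limit in \eqref{Eq: heating} is therefore at most $\tau(|a_m|^2)=O(1/m)$.
		Since $m$ is arbitrary, Equation \eqref{Eq: heating} follows.

		\item[$\boxed{\eqref{Eq: ETH}}$]
		This is Equation \eqref{Eq: heating} for the stationary density matrices $\rho=|\Psi\rangle\langle\Psi|$.

		\item[$\boxed{\eqref{Eq: ETH local}}$]
		For a joint eigenvector $\Psi_l$ and a local $b$ we have $\langle\Psi_l,b\Psi_l\rangle=\langle\Psi_l,\overline\gamma_L(b)\Psi_l\rangle$.
		By \eqref{Eq: ETH} this tends to $\tau(b)$, uniformly in $l$.
		Furthermore, $\langle\Psi_k,\gamma^n(a)\Psi_l\rangle$ differs from $\langle\Psi_k,a\Psi_l\rangle$ only by a phase.
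		Averaging over $n=1,\ldots,m$ with the inverse phases, the Cauchy--Schwarz inequality gives
		\begin{align*}
			|\langle\Psi_k,a\Psi_l\rangle|^2
			\leq\frac1{m^2}\sum_{n,n'=1}^m\big|\langle\Psi_l,\gamma^n(a)^*\gamma^{n'}(a)\Psi_l\rangle\big|\,.
		\end{align*}
		As $L\to\infty$ the right-hand side converges, uniformly in $l$, to $m^{-2}\sum_{n,n'}|\tau(\gamma^n(a)^*\gamma^{n'}(a))|=O(1/m)$.
		Letting $m\to\infty$ concludes the proof.\qedhere
	\end{description}
\end{proof}

\begin{remark}
	Two immediate consequences are worth recording.
	\begin{enumerate}[(i)]
		\item
		For fixed $\ell$, the entanglement entropy of $\ell$ consecutive sites tends to the maximal value $\ell\log\dim\cK$, uniformly over all joint eigenvectors of $\mathsf F_L$ and of the shift.
		\item
		For every $\gamma$-invariant state $\omega$ on $\cA$, the time averages $T^{-1}\sum_{t<T}\omega\circ\cF^t$ converge weakly$^*$ to $\tau$.
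		No clustering assumption on $\omega$ is needed.
	\end{enumerate}
\end{remark}

\appendix
\section{States invariant under both symmetries}
\label{App: whitening}

This appendix proves Lemma \ref{Lem: whitening}.
Since orbit sizes are powers of $2$, its hypotheses say that $\varphi$ is invariant under the group $\Gamma$ generated by
\begin{align*}
	F_1:=G_1^{N/32}\,,\qquad F_2:=G_2^{N/2}\,.
\end{align*}

Each $F_i$ is the tensor product of a power of $G$, acting on the clocks, with an automorphism of the auxiliary chain.
The auxiliary chain consists of $32$ copies of a chain with three layers of qubits.
On it, $F_1$ permutes the copies cyclically.
The automorphism $F_2$ acts on the copy $2^j$, $0\leq j\leq4$, as an automorphism $t_j$ of the three-layer chain, and it acts trivially on the other copies.

The automorphisms $t_0,t_1,t_2,t_3$ apply $\mathrm H_1$, $\mathrm{CNOT}_{12}$, $\mathrm{SWAP}_{12}$, $\mathrm{SWAP}_{23}$ at every site.
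Because $d_{(16,1)}=0$ and $d_{(16,2)}=1$, the automorphism $t_4$ exchanges the layer $1$ at the site $s$ with the layer $2$ at the site $s-1$.

For two layers $a\neq b$ of the same copy, for $P,P'\in\{\sigma^x,\sigma^z\}$ and for $n\in\bbZ$, we define the controlled gates
\begin{align*}
	C_n^{P,P'}:=\prod_s\Ad\tfrac12\big(1+P_{a,s}+P'_{b,s+n}-P_{a,s}P'_{b,s+n}\big)\,.
\end{align*}
They act trivially on the clocks and on all other copies.

\begin{lemma}\label{Lem: controlled gates}
	The group $\Gamma$ contains all the automorphisms $C_n^{P,P'}$.
\end{lemma}
\begin{proof}
	Fix a copy $i$.
	Conjugating $F_2$ by a power of $F_1$, we obtain $T_j\in\Gamma$ which acts as $t_j$ on the copy $i$.
	The only copies on which $T_j$ acts non-trivially are $i+2^h-2^j$, $0\leq h\leq4$.

	For $j\neq l$ these two sets of copies meet only in $i$.
	Indeed, suppose that $2^h+2^l\equiv2^{h'}+2^j$ modulo $32$.
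	Both sides lie in $[2,32]$, so they are equal.
	Comparing binary expansions gives $h=j$ and $h'=l$.
	Since the actions on the clocks commute, the commutator $[T_j,T_l]$ acts as $[t_j,t_l]$ on the copy $i$ and trivially on everything else.

	Conjugation by $T_j$ acts on automorphisms of the copy $i$ as conjugation by $t_j$.
	Hence $\Gamma$ contains, on the copy $i$, the normal closure of the commutators $[t_j,t_l]$ in $\Gamma_0:=\langle t_0,\ldots,t_4\rangle$.
	This is the commutator subgroup of $\Gamma_0$.

	The group $\Gamma_0$ contains the permutations of the layers, the Hadamard gates on each layer, and the CNOT gates between any two layers.
	Thus its commutator subgroup contains $\mathrm{CNOT}_{13}=[\mathrm{CNOT}_{12},\mathrm{CNOT}_{23}]$, which is $C_0^{\sigma^z,\sigma^x}$ for $(a,b)=(1,3)$.
	The element $t_4t_2$ shifts the layer $1$ by one site and fixes the layer $3$.
	Conjugating $\mathrm{CNOT}_{13}$ by powers of $t_4t_2$, by Hadamard gates and by permutations of the layers, we obtain every $C_n^{P,P'}$.
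\end{proof}

\begin{proof}[Proof of Lemma \ref{Lem: whitening}]
	Let $W\neq1$ be a tensor product of Pauli matrices on the auxiliary qubits at the sites in $[-r,r]$, and let $x$ be an operator on the clocks.
	We have to show that $\varphi(x\otimes W)=0$.

	Choose a copy, a layer $a$ in it and $P\in\{\sigma^x,\sigma^z\}$ such that
	\begin{align*}
		S:=\{s\in\bbZ\,|\,P_{a,s}\text{ anticommutes with }W\}\neq\emptyset\,.
	\end{align*}
	Let $b$ be another layer of the same copy.
	Up to a sign, $C_n^{P,P'}$ acts on a Pauli string by the following rule.
	It multiplies the string by $P'_{b,s+n}$ for each $s$ such that the string anticommutes with $P_{a,s}$.
	It also multiplies the string by $P_{a,s-n}$ for each $s$ such that the string anticommutes with $P'_{b,s}$.
	Neither operation changes the set $S$.

	Set $\delta:=\max S-\min S\leq2r$ and $\ell:=10(r+1)$.
	For $k\geq1$ we define the self-adjoint unitaries
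	\begin{align*}
		W_k:=C_\ell^{P,\sigma^z}C_{2\ell}^{P,\sigma^z}\cdots C_{(k-1)\ell}^{P,\sigma^z}\,C_{k\ell+\delta}^{P,\sigma^x}(W)\,.
	\end{align*}
	The rule above gives
	\begin{align*}
		W_k=\pm\,W\,R_k\prod_{s\in S}\sigma^x_{b,s+k\ell+\delta}\prod_{j=1}^{k-1}\prod_{s\in S}\sigma^z_{b,s+j\ell}\,.
	\end{align*}
	Here $R_k$ is a product of operators $P_{a,s}$, each at distance at most $3r$ from a non-zero multiple of $\ell$.
	Thus all the new factors are located outside $[-r,r]$, and the $R_k$ commute with each other.

	Let $k<k'$.
	The only factors of $W_k$ and $W_{k'}$ which fail to commute are the $\sigma^x$ on $S+k\ell+\delta$ and the $\sigma^z$ on $S+k\ell$.
	These two sets share exactly one site.
	Hence the $W_k$ anticommute pairwise, and $\|W_1+\cdots+W_m\|=\sqrt m$.

	By Lemma \ref{Lem: controlled gates}, $\varphi(x\otimes W_k)=\varphi(x\otimes W)$ for every $k$.
	Averaging over $k=1,\ldots,m$, we find $|\varphi(x\otimes W)|\leq\|x\|/\sqrt m$.
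	Since $m$ is arbitrary, $\varphi$ is white.
\end{proof}

\end{document}
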